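\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,latexsym}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\def\A{\mathbb{A}}
\def\g{\mathfrak{g}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\OO{\mathcal{O}}
\def\eps{\varepsilon}
\def\ord{\operatorname{ord}}
\def\Re{\operatorname{Re}}
\newcommand{\rs}[2]{\big(\tfrac{#1}{#2}\big)}

\begin{document}

\title{The Fourth Moment of the Fourier Coefficients of Theta Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
The Fourier coefficients of the theta representation on the $r$-fold cover of $SL_2$ are residues of Dirichlet series built from Gauss sums of order $r$. When $r\ge4$, the Hecke operators leave most of them undetermined. We show that for every $r\ge4$ their fourth moment, taken over the indices of norm at most $X$, is $X^{1+o(1)}$. Thus they satisfy the Ramanujan bound in fourth power mean, and $X^{1-o(1)}$ of them are nonzero. We also bound their mixed moment with the coefficients of a cuspidal theta representation.
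\end{abstract}

\maketitle

\section{Introduction and Main Results}\label{intro}

Fix an integer $r\ge4$ and a number field $F$ which contains the group $\mu_r$ of $r$-th roots of unity and in which $-1$ is an $r$-th power. (The last condition is automatic for odd $r$.) Write $\A$ for the adele ring, $G=SL_2$, and $\widetilde G(\A)$ for the $r$-fold metaplectic cover of $G(\A)$. Choose a finite set $S$ of places that contains the archimedean places, those dividing $r$ and those ramified over $\mathbb Q$, and for which the ring $R$ of $S$-integers is principal. For $x\in F_S=\prod_{\nu\in S}F_\nu$ put $|x|=\prod_{\nu\in S}|x|_\nu$, so that $|m|$ is the norm of $m\in R$. Let $U=(R^\times)^r$. By a \emph{class} we mean one of the finitely many cosets of $(F_S^\times)^r$ in $F_S^\times$.

Let $\g(m,c)$ be the Gauss sum of order $r$, which is recalled in Section~\ref{theta}. For a class $\eta$ and $0\ne m\in R$, Kubota's Dirichlet series is
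$$\mathcal D(s,m,\eta)=\sum_{c\in(R\cap\eta)/U}\g(m,c)\,|c|^{-1-s}.$$
These series make up the $m$-th Fourier coefficient of the Eisenstein series on $\widetilde G(\A)$. The residues of the Eisenstein series at $s=1/r$ form the theta representation of Kazhdan and Patterson \cite{K-P}. So the residues $\rho(m,\eta)$ of $\mathcal D(s,m,\eta)$ at that point are its Fourier coefficients.

\begin{definition}
The size of the $m$-th theta coefficient is $\tau(m)=|m|^{1/2r}\max_\eta|\rho(m,\eta)|$.
\end{definition}

This number depends only on the ideal $mR$. The Ramanujan bound would be the estimate $\tau(m)\ll|m|^\eps$ for $m$ free of $r$-th powers.

For the cubic cover the coefficients were computed by Patterson \cite{P1}. For $r\ge4$ the Whittaker models are not unique, and the Hecke relations of \cite{K-P} do not determine the coefficients at squarefree indices. There are conjectural formulas for $r=4$ (see Eckhardt and Patterson \cite{E-P}) and, in part, for $r=6$ (Chinta, Friedberg and Hoffstein \cite{C-F-H}). For $r=5$ we know of no conjectural formula. As for size, convexity gives $\tau(m)\ll|m|^{1/4+\eps}$ \cite{P2}, and the second moment is accessible by the Rankin-Selberg method; see de Faveri, Dunn and Hoffstein \cite{dF-D-H} for $r=4$.

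The fourth moment is harder. For cusp forms of half-integral weight it is bounded by combining Waldspurger's formula with Heath-Brown's quadratic large sieve \cite{HB}. On higher covers there is no such formula, and the large sieve loses a power. The strongest large sieve for characters of order $r$, due to de Faveri \cite{dF}, is expected to be optimal, and in the relevant range it can give nothing smaller than $X^{1+1/r}$. We determine the true exponent.

\begin{theorem}\label{th1}
Let $r\ge4$ and $\eps>0$. For large $X$ we have
$$X^{1-\eps}\ll\sum_{|m|\le X}\tau(m)^4\ll X^{1+\eps},$$
where the sum is over the nonzero ideals $mR$. The number of these ideals with $\tau(m)\ne0$ is $\gg X^{1-\eps}$.
\end{theorem}

The proof also applies to cuspidal theta representations, in the sense of Friedberg and Ginzburg \cite{F-G}. On covers of $GL_2$ these were classified by Flicker \cite{F}. Let $\theta$ be a vector in a unitary representation of this kind, and let $W_m$ be its $m$-th Fourier coefficient. Take $S$ so large that outside $S$ the vector is spherical and the local components are theta representations. Fix a compact set $\mathcal K\subset F_S^\times$, and let $\tau_\theta(m)$ be the supremum of $|m|^{1/2}|W_m(\mathrm{diag}(y,y^{-1}))|$ over the $y\in F_S^\times$ with $my^2\in\mathcal K$.

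\begin{theorem}\label{th2}
We have $\sum_{|m|\le X}\tau_\theta(m)^2\,\tau(m)^2\ll X^{1+\eps}$, where $m$ runs over the nonzero elements of $R$ modulo $U^2$.
\end{theorem}

We do not obtain asymptotic formulas, and we do not bound the fourth moment of $\tau_\theta$ itself.

Here is the plan. One may think of $\tau(m)$ as a sum of $\g(m,c)/|c|$ over $|c|\asymp|m|^{1/2}$. Let $T(\Delta)$ be the mean value of
$$\tau(m)^2\,\Big|\sum_{|c|\asymp Y}\g(m,c)/|c|\Big|^2$$
over $|m|\le Y^2/\Delta$. We want to bound $T(1)$. In Sections~\ref{duality} and \ref{constant} we regard $\g(m,c)W_m$ as the Fourier coefficient of a vector of level $c$ in the theta representation. The Rankin-Selberg functional equation then turns $T(\Delta)$ into a second \emph{positive} sum, of length $\Delta Y^2$. In Section~\ref{inflation} we apply the periodicity of the theta coefficients to the second sum. Up to factors $Y^\eps$, this gives
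$$T(1)\ll\Delta^{-3/2r}\big(T(\Delta)+\Delta\big).$$
In Section~\ref{final} the functional equation of Kubota's series gives
$$T(\Delta)\ll\Delta^{1/r}\,T(1)+\Delta.$$
Since $3/2r>1/r$, the two estimates together bound $T(1)$.

Two things need care. The theta representation has a constant term, and this contributes to the Rankin-Selberg identity. Also, common factors of $m$ and $c$ give rise to twisted sums whose conductors are too large for Kubota's functional equation. We show that, after dualizing, these twisted sums are parts of the untwisted sum.

Lengthening a positive sum before dualizing it is a device of Heath-Brown \cite{HB}. Li \cite{L} combined it with the functional equation of the inner sum in his work on quadratic twists, and our argument follows that pattern. The role of $r$-th powers in the dual sum is also central in \cite{dF}. The regularization is Zagier's \cite{Z}, which was applied to theta functions in \cite{dF-D-H}, and the removal of coprimality conditions follows \cite{P2}.

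\section{Theta Functions and Gauss Sums}\label{theta}

We identify $\mu_r$ with a subgroup of $\mathbb C^\times$. A subscript $S$ refers to the places in $S$, and a superscript $S$ to the others. Fix a nontrivial character $\psi$ of $F\backslash\A$ that is unramified outside $S$. Let $N$ be the upper unipotent subgroup, and let $n(x)$, $\bar n(x)$ be the canonical lifts of the upper and lower unipotent matrices. Put $w(a)=n(a)\bar n(-1/a)n(a)$, $w=w(1)$ and $h(a)=w(a)w^{-1}$. At each place
\begin{equation}\label{steinberg}
\begin{gathered}
h(a)h(b)=(a,b)\,h(ab),\qquad wh(a)w^{-1}=h(1/a)=h(a)^{-1},\\
\bar n(x)=n(1/x)\,h(-1/x)\,w\,n(1/x),
\end{gathered}
\end{equation}
where $(\ ,\ )$ is the Hilbert symbol of order $r$. It satisfies $(a,a)=(a,-1)=1$. For $a\in F^\times$ the element $h_S(a)h^S(a)$ lies in $G(F)$.

For a prime $p$ of $R$ write $q=|p|$, let $\OO$ be the ring of integers of $F_p$, and let $\p$ be its maximal ideal. The cover splits over $K_p=SL_2(\OO)$. Let $\chi(x)=\chi_p(x)$ be $(x,p)_p$ for $x\in\OO^\times$ and zero otherwise. Put $\rs xc=\prod_{p|c}\chi_p(x)^{\ord_pc}$. All powers of these symbols are taken to vanish where the symbols do. The reciprocity law reads $\rs cd=(d,c)_S\rs dc$. Define
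$$\g_j(u,c)=\sum_{x\in(R/cR)^\times}\rs xc^j\psi^S(ux/c),\qquad \g=\g_1,\qquad\g'=\g_{-2}.$$
If $x$ and $d$ are prime to $c$, then
\begin{equation}\label{twisted}
\g_j(ux,c)=\rs xc^{-j}\g_j(u,c),\qquad \g_j(u,dc)=\rs cd^j\rs dc^j\,\g_j(u,d)\,\g_j(u,c).
\end{equation}
For $i\ge1$, the sum $\g_j(u,p^i)$ vanishes except in two cases. Either $i=\ord_pu+1$, and its absolute value is at most $q^{i-1/2}$; or else $i\le\ord_pu$ and $r\mid ij$.

For $g\in\widetilde G_S$ let $\|g\|=\prod_{\nu\in S}\|g\|_\nu$, where $\|g\|_\nu$ is the standard norm of the bottom row, normalized so that $\|h(a)g\|=|a|^{-1}\|g\|$. We use the same notation on $\widetilde G(\A)$. Unless otherwise specified, $g$ is integrated over $N_S\backslash G_S$, and then
\begin{equation}\label{scale}
\int f(h(a)g)\,dg=|a|^2\int f(g)\,dg.
\end{equation}
We write $[\,\cdot\,]$ for the indicator of a condition.

Let $f$ be a function on $N_S\backslash\widetilde G_S$ on which $\mu_r$ acts by the $j$-th power, and let $0\ne\q\in R$. Extend $f$ to $\widetilde G_SN(\A^S)K_0(\q)$ by making it independent of the last two factors, and extend it by zero elsewhere. Here $K_0(\q)\subset\prod_pK_p$ is the usual congruence subgroup. By the Bruhat decomposition and \eqref{steinberg}, for $u\in R$ the $u$-th Fourier coefficient of $E(g)=\sum_{\gamma\in N(F)\backslash G(F)}f(\gamma g)$ at $g\in\widetilde G_S$ is
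\begin{equation}\label{fourier}
[u=0]\sum_{\epsilon\in R^\times}f(h_S(\epsilon)g)+\sum_{0\ne c\in\q R}\g_{-j}(u,c)\int_{F_S}f\big(w_S(-1/c)n(x)g\big)\psi_S(-ux)\,dx.
\end{equation}

The Eisenstein series is the case where $j=1$, $\q=1$, the function $f$ is finite under the maximal compact subgroup, and $f(h(a)g)=|a|^{1+s}f(g)$ for $a\in(F_S^\times)^r$. In that case the sums are taken modulo $U$. Its residue $\theta$ at $s=1/r$ will be called a \emph{theta function}. Write $W_m(\varphi)(g)=\int_{F\backslash\A}\varphi(n(x)g)\psi(-mx)\,dx$ and $W_m=W_m(\theta)$. Note that $W_{ma^2}(\varphi)(g)=W_m(\varphi)(h(a)g)$ for $a\in F^\times$. By \eqref{fourier}, for $0\ne m\in R$ we have
\begin{equation}\label{whit}
\begin{gathered}
W_m(g)=\sum_\eta J_\eta(m,g)\,\overline{\rho(m,\eta)},\\
J_\eta(m,g)=|c|^{1+1/r}\int_{F_S}f\big(w_S(-1/c)n(x)g\big)\psi_S(-mx)\,dx\qquad(c\in\eta).
\end{gathered}
\end{equation}
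These integrals converge absolutely, and $J_\eta(m,g)\ll\|g\|^{1/r-1}$.

We use the following standard facts. See \cite{K-P}, and for (c) also Brubaker and Bump \cite{B-B} and \cite{E-P,P2}.

\smallskip
(a) Nonzero theta functions exist. They are square integrable, and $W_0(h(a)g)=|a|^{1-1/r}W_0(g)$ for $a\in(\A^\times)^r$.

(b) (Periodicity) For $0\ne e\in R$ we have $\rho(me^r,\eta)=\rho(m,\eta)$. By \eqref{whit} it follows that $W_{me^{2r}}(g)=|e|^{1-r}W_m(h_S(e^r)g)$ for $g\in\widetilde G_S$.

(c) Let $\zeta^S$ be the partial zeta function of $F$. The function
$$\Xi(s,m,\eta)=(s^2-r^{-2})\Big(\frac{\Gamma(1+rs)}{\Gamma(1+s)}\Big)^{[F:\mathbb Q]/2}\zeta^S(1+rs)\,\mathcal D(s,m,\eta)$$
is entire of finite order, and $\Xi(-s,m,\eta)=|m|^s\sum_{\eta'}p_{\eta,\eta'}(s)\,\Xi(s,m,\eta')$. The functions $p_{\eta,\eta'}$ depend on $m$ only through its class. They are holomorphic, and bounded in vertical strips, for $\Re s\ge0$.
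\smallskip

The following conventions are in force from now on. The variables $c,v$ run over $(R\smallsetminus0)/U$, the variable $m$ runs over $(R\smallsetminus0)/U^2$, and $b,d,e$ run over fixed generators of the nonzero ideals. The number $X$ is large, and all other parameters lie between two fixed powers of $X$. A quantity is \emph{negligible} if it is $O(X^{-A})$ for every $A$. We write $x\lesssim y$ if $x\le O(X^\eps y)$ up to a negligible error. Here $\eps$ is arbitrarily small and may change from line to line. A \emph{weight} is a smooth function $V$, supported in $[1/2,2]$, with $V^{(j)}\ll X^{(j+1)\eps}$. Mellin integrals of such functions may be cut off at height $X^\eps$. We use freely that a given ideal has $\lesssim1$ divisors, and that there are $\lesssim1$ ideals of norm $X^{O(1)}$ composed of its prime factors.

Fix a theta function $\theta$. Uniform moderate growth and integration by parts give, with $C$ independent of $A$,
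\begin{equation}\label{decay}
W_m(g)\ll_A(\|g\|+\|g\|^{-1})^C\prod_{\nu\in S}\big(1+|m|_\nu\|g\|_\nu^{-2}\big)^{-A}.
\end{equation}
Define
$$\Omega_M(m,v)=\frac1M\int_{|v|^2\|g\|^2\le M}|W_m(g)|^2\,dg.$$
By \eqref{decay}, in a sum weighted by $\Omega_M$ the terms with $|mv^2|>X^\eps M$ are negligible. For the same reason, in all sums of $W_m$ with $m\neq0$ we may assume that $|m|$, $|v|$ and $\|g\|^{\pm1}$ are at most $X^{O(1)}$.

\begin{lemma}\label{compare}
(i) $\Omega_M(m,v)\lesssim|v|^{-2/r}M^{1/r-1}|m|^{-1/r}\tau(m)^2$.

(ii) There are a constant $C$ and finitely many theta functions such that, for $X/2<|m|\le X$, we have $\tau(m)^2\ll X\sum_\theta\Omega_{CX}(m,1)$.
\end{lemma}

\begin{proof}
By \eqref{decay} we may restrict the integral to $|m|_\nu\le X^\eps\|g\|_\nu^2$ for all $\nu\in S$. The part of this region on which $\|g\|^2\asymp Z$ has measure $\lesssim Z$. Now (i) follows from \eqref{whit}.

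For (ii), choose $y\in(F_S^\times)^r$ with $my^2$ in a fixed compact set. Then $J_\eta(m,h(y))=|y|^{1-1/r}J_\eta(my^2,1)$. For each class $\eta'$ take a continuous section $f_{\eta'}$ supported where $c\in\eta'$ and $x$ is near $0$. With a suitable normalization, the matrix of the numbers $J_\eta(my^2,1)$ attached to these sections is close to the identity. This remains true if we approximate them uniformly by sections that are finite under the maximal compact subgroup. Hence $\tau(m)\ll|m|^{1/2}\sum_{\theta}|W_m(h(y))|$. By Sobolev's inequality and \eqref{scale}, $|W_m(h(y))|^2$ is bounded by the sum of $\Omega_{CX}(m,1)$ over finitely many derivatives of $\theta$. These are again theta functions.
\end{proof}

\section{The Duality}\label{duality}

We begin with a local computation. Fix $p$, and let $c$ be a uniformizer of $F_p$. With $\pi$ denoting right translation by $\widetilde G(F_p)$, put
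$$\mathsf A_c=\sum_{x\in\OO/\p}\pi\big(\bar n(cx)h(1/c)\big),\qquad \mathsf B_c=q^{-2}\sum_{x\in\OO/\p^2}\pi\big(n(x)h(c)\big).$$
These act on genuine $K_p$-fixed forms $\varphi$. Let $k=\ord_pm$. We express Fourier coefficients, at points $g$ with $g_p=1$, by means of three operations on $W_m(\varphi)$:
$$T_c^{1}=\pi(h(c)),\qquad T_c^{-1}=\pi(h(1/c)),\qquad T_c^0=q^{-1/2}\sum_{x\in\OO/\p}\chi(x)\psi_p(mx/c).$$
The result of $T_c^{\pm1}$ is zero unless $k\pm2\ge0$. The scalar $T_c^0$ gives zero unless $k=0$, and then it has absolute value one. By \eqref{steinberg},
\begin{equation}\label{unit}
T^j_{c\epsilon}=\chi(\epsilon)\,T^j_c\qquad(\epsilon\in\OO^\times,\ j=0,\pm1).
\end{equation}

\begin{lemma}\label{local}
An element of the Iwahori subgroup with lower right entry $y$ multiplies $\mathsf A_c\varphi$ by $\chi(y)^2$ and $\mathsf B_c\varphi$ by $\chi(y)^{-2}$. The squared norms of these vectors are $q\|\varphi\|^2$ and $q^{-2}\|\varphi\|^2$. The $m$-th Fourier coefficients are as follows:
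\begin{align*}
\mathsf A_c\varphi&:\ q^{1/2}T_c^0+T_c^{-1},&\pi(w)\mathsf A_c\varphi&:\ q\,[k\ge-1]\,T_c^1,\\
\mathsf B_c\varphi&:\ [k\ge0]\,T_c^1,&\pi(w)\mathsf B_c\varphi&:\ q^{-2}(q^{1/2}T_c^0+T_c^{-1})+\xi q^{-1/2}[k=-1]\,T_c^1.
\end{align*}
Here $|\xi|=1$, and $\xi$ is independent of $c$.
\end{lemma}

\begin{proof}
By the Iwahori factorization, the two vectors are multiples of the averages of $\pi(h(c^{\mp1}))\varphi$ over the pro-unipotent radical. The action of the torus is read off from \eqref{steinberg}.

For $\ord_px=-j<0$ we have $\langle\pi(n(x))\varphi,\varphi\rangle=\langle\pi(h(x))\varphi,\varphi\rangle$. When $x$ is multiplied by a unit this transforms by $\chi^{\pm j}$. So its sum over the $x$ of valuation $-j$ vanishes for $j=1,2$. This gives the norms.

For a unit $x$, relation \eqref{steinberg} gives
\begin{align*}
\pi\big(\bar n(cx)h(1/c)\big)\varphi&=\chi(x)^{-1}\pi\big(n(1/cx)\big)\varphi,\\
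\pi\big(\bar n(x)h(1/c)\big)\varphi&=\chi(x)^{-2}\pi\big(n(1/x)h(c)\big)\varphi.
\end{align*}
The first identity gives the coefficient of $\mathsf A_c\varphi$. The second gives
$$q^2\pi(w)\mathsf B_c\varphi=\mathsf A_c\varphi+\sum_{x\in(\OO/\p^2)^\times}\chi(x)^2\pi\big(n(x)h(c)\big)\varphi.$$
The resulting Gauss sum vanishes unless $k=-1$, and then it has absolute value $q^{3/2}$. The other two entries follow from the orthogonality of additive characters, since $\pi(w)\mathsf A_c\varphi=\sum_x\pi(n(cx)h(c))\varphi$.
\end{proof}

Next we recall the Rankin-Selberg identity. Let $\varphi,\varphi'$ be linear combinations of translates of $\theta$ by $\widetilde G(\A^S)$. For a Schwartz function $\Phi$ on $\A^2$ put
$$\widehat\Phi(x,y)=\int\Phi(x',y')\psi(x'y-y'x)\,dx'dy'.$$
For $u\in F$ put
$$Z_u(\Phi)=\int\limits_{N(\A)\backslash G(\A)}W_u(\varphi)(g)\,\overline{W_u(\varphi')(g)}\,\Phi((0,1)g)\,dg.$$
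For $u=0$ we insert $\|g\|^s$ and continue analytically to $s=0$. This is possible because, by (a), the integral is then made up of Tate integrals at the point $2/r+s$.

\begin{lemma}\label{poisson}
The quantity $\sum_{u\in F}Z_u(\Phi)+\Phi(0)\langle\varphi,\varphi'\rangle$ is unchanged when $\Phi$ is replaced by $\widehat\Phi$.
\end{lemma}

\begin{proof}
By Poisson summation, $\sum_{\xi\in F^2}\Phi(\xi g)=\sum_{\xi\in F^2}\widehat\Phi(\xi g)$. Let $\delta(g)$ be the minimum of $1$ and the numbers $\|\gamma g\|$ with $\gamma\in G(F)$. Multiply both sides by $\varphi\overline{\varphi'}\delta^s$ with $\Re s$ large, integrate over $G(F)\backslash G(\A)$, and unfold the nonzero $\xi$. The heights of two independent vectors have product at least $1$. Hence $\delta(g)=\|g\|$ when $\|g\|<1$. The integral over $\|g\|\ge1$, and the terms with $u\ne0$, converge absolutely for $\Re s\ge0$. Now continue to $s=0$.
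\end{proof}

A \emph{sequence of length $Y$} is a function $\beta\lesssim1/Y$ on $(R\smallsetminus0)/U$, supported on squarefree $c$ that lie in a single class and satisfy $Y/2\le|c|\le2Y$. It is \emph{standard} if there are a weight $V$, a class $\eta$ and a modulus $Q$ such that $\beta(c)=|c|^{-1}V(|c|/Y)$ for all squarefree $c\in\eta$ prime to $Q$, and $\beta(c)=0$ otherwise. Define
$$\beta_d(c)=|d|\,\beta(dc),\qquad\beta^f(c)=\rs fc^2\beta(c),\qquad\beta_d^f=(\beta_d)^f.$$
Thus $\beta_d$ has length $Y/|d|$, and it vanishes unless $d$ is squarefree. If $\beta$ is standard then so is $\beta_d$. A \emph{shift} of $\beta$ is a sequence $\beta(c)(|c|/Y)^s$ with $\Re s$ bounded and $|s|\le X^\eps$. Shifts of standard sequences are standard.

For squarefree $c$ let $\theta_c$ be the result of applying $\mathsf A_c$ to $\theta$ at every $p\mid c$. For $g\in\widetilde G_S$ put
\begin{align*}
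\ell(\beta;m,v,g)&=\sum_c\beta(c)\rs vc^{-2}W_m(\theta_c)(g),\\
\ell^*(\beta;m,v,g)&=\sum_c\beta(c)\,\g'(v,c)\,W_m(g\,h^S(c)).
\end{align*}
Put also
$$\lambda_d(m,v)=\prod_{p|d}\big([p^2|mv]+q[p^3|v]\big),\qquad\lambda_d^*(v)=\prod_{p|d}\big(q^{-2}+q^{-1}[p|v]\big).$$
For a function $\phi$ on $(0,\infty)$ define two Hermitian forms:
\begin{align*}
P(\beta,\phi)&=\sum_{d,v,m}\lambda_d(m,v)\int|\ell(\beta_d^d;m,v,g)|^2\,\phi(|v|^2\|g\|^2)\,dg,\\
P^*(\beta,\phi)&=\sum_{d,v,m}\lambda^*_d(v)\int|\ell^*(\beta_d;m,v,g)|^2\,\phi(|dv|^2\|g\|^2)\,dg.
\end{align*}
Both are nonnegative when $\phi$ is. Let $P_0$ and $P_0^*$ be the corresponding terms with $m=0$. In these the integral is taken modulo $h_S(U)$, and the sum over $v$ is regularized by inserting $\|g\|^s$ as above. The coefficient of $\beta(c)\overline{\beta(c')}$ in a Hermitian form is denoted by the subscript $c,c'$.

\begin{proposition}\label{identity}
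There are positive decreasing functions $\phi,\phi^*$, whose Mellin transforms are holomorphic and rapidly decreasing in vertical strips in $\Re s>0$, with the following property. For $M>0$ and squarefree $c,c'$ in the same class,
\begin{equation}\label{dual}
\frac1M(P+P_0)_{c,c'}\Big(\phi\Big(\frac{\cdot}{M}\Big)\Big)=(P^*+P_0^*)_{c,c'}\Big(\phi^*\Big(\frac{M\,\cdot}{|cc'|^2}\Big)\Big)+E_{c,c'}.
\end{equation}
Here $E_{c,c'}=0$ unless $cR=c'R$, and $E_{c,c'}\ll|c|^{1+\eps}(1+|c|^2/M)$. Moreover $E_{1,1}=C_1\|\theta\|^2+O(1/M)$ with $C_1>0$.
\end{proposition}

\begin{proof}
\emph{The data.} We apply Lemma~\ref{poisson}, extended linearly to sums of triples $(\varphi,\varphi',\Phi)$. At $S$ we take $\Phi_S(\xi)=\Phi^0(\xi/y)$. Here $|y|^2=M$, and $\Phi^0$ is the product of the Gaussians and of the characteristic functions of the standard lattices. At $p\notin S$ we list the two operators that are applied to $\theta$, followed by $\Phi_p$:
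\begin{align*}
p\nmid cc':&\quad\big(1,\ 1,\ 1_{\OO\times\OO}\big),\\
p\mid c,\ p\nmid c':&\quad\big(\mathsf A_c,\ 1,\ (q+1)\,1_\p\otimes\chi^{-2}\big),\\
p\nmid c,\ p\mid c':&\quad\big(1,\ \mathsf A_{c'},\ (q+1)\,1_\p\otimes\chi^{2}\big),\\
p\mid(c,c'):&\quad\big(\mathsf A_c,\ \mathsf A_{c'},\ (q+1)1_{\p\times\OO^\times}\big)+\big(\mathsf B_c,\ \mathsf B_{c'},\ (q+1)q^4\,1_{\p^2\times\p}\big).
\end{align*}
Put $G_p(c)=\sum_{x\in\OO/\p}\chi(x)^{-2}\psi_p(x/c)$. In the second case the Fourier transform is
$$(x,y)\mapsto(q+1)q^{-2}G_p(c)\,\chi(cx)^2\,1_{\p^{-1}}(y).$$
In the last case the two Fourier transforms are
$$(q+1)\big(q^{-1}1_{\OO\times\p^{-1}}-q^{-2}1_{\p^{-1}\times\p^{-1}}\big)\qquad\text{and}\qquad(q+1)\,q\,1_{\p^{-1}\times\p^{-2}}.$$
The terms with $\Phi(0)$ and $\widehat\Phi(0)$, divided by $M$, make up $E_{c,c'}$. They vanish if the second or third case occurs. By the norms in Lemma~\ref{local}, a prime $p\mid(c,c')$ contributes at most $(q+1)q^2$ to the first term and $q+1$ to the second. This proves the assertions about $E_{c,c'}$.

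\emph{Unfolding.} Outside $S$ write $g^S=h^S(1/v)\kappa$, with $v\in F^\times/R^\times$ and $\kappa\in\prod K_p$, and translate on the left by the rational element $h(v)$. Then $\sum_uZ_u(\Phi)$ becomes
$$\sum_{v\in F^\times/R^\times}\ \sum_{m\in F}\iint W_m(\varphi)(g\kappa)\,\overline{W_m(\varphi')(g\kappa)}\ \Phi_S((0,v)g)\,\Phi^S((0,v)\kappa)\,d\kappa\,dg.$$
Average over the $y$ with $|y|^2=M$, modulo $U$, and group the $m$ into orbits under $U^2$. This replaces $\Phi_S((0,v)g)$ by $\phi(|v|^2\|g\|^2/M)$, where $\phi(\|\xi\|^2)$ is a constant multiple of $\int_{|z|=1}\Phi^0(z\xi)\,dz$. The same applies to $\widehat\Phi$, with an extra factor $M$, and it defines $\phi^*$. On that side we also replace $v$ by $v/cc'$.

In each triple the integrand is invariant under the Iwahori subgroup. So the integral over $K_p$ equals $\frac1{q+1}$ times the value at $\kappa_p=1$, plus $\frac q{q+1}$ times the value at $\kappa_p=w$. We evaluate these by Lemma~\ref{local}. Write $l=\ord_pv$, and $|T^j|^2$ for $T_c^j\otimes\overline{T_{c'}^j}$. Put $\Theta=q^{1/2}T^0+T^{-1}$, so that $|\Theta|^2=q|T^0|^2+|T^{-1}|^2$.

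If $p\nmid cc'$, both sides give the condition $k,l\ge0$. If $p\mid c$ and $p\nmid c'$, the left side gives $\chi(v)^{-2}\Theta$ and the right side gives $G_p(c)\chi(v/c')^2T_c^1$; the second form forces $k\ge0$. The third case is the conjugate of this one. If $p\mid(c,c')$, the left side gives
\begin{equation}\label{left}
[l=0]\,|\Theta|^2+q^4\big([l\ge1,k\ge0]+[l\ge2,k=-1]\big)|T^1|^2+q[l\ge2]\,|\Theta|^2.
\end{equation}
On the right side the two triples give
\begin{gather*}
(q^{-1}-q^{-2})[l\ge1]\,|\Theta|^2+\big(q^2[l\ge2]-q[l\ge1]\big)[k\ge-1]\,|T^1|^2,\\
q[l\ge0,k\ge0]\,|T^1|^2+[l\ge1]\big(q^{-2}|\Theta|^2+q[k=-1]\,|T^1|^2\big).
\end{gather*}
The negative term cancels, and the sum is
\begin{equation}\label{right}
q[l=0,k\ge0]\,|T^1|^2+q^{-1}[l\ge1]\,|\Theta|^2+q^2[l\ge2,k\ge-1]\,|T^1|^2.
\end{equation}

\emph{The terms with $l=0$.} Take the first term of \eqref{left} at every $p\mid(c,c')$. This gives the $(c,c')$ coefficient of $|\ell|^2$. On the right side we have the additional factor
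$$\prod_{p|c,\,p\nmid c'}\chi_p(c')^{-2}\prod_{p|c',\,p\nmid c}\chi_p(c)^2=\prod_{p\notin S,\ p\nmid(c,c')}(c,c')_p^2=\prod_{p|(c,c')}\chi_p(c'/c)^2,$$
because $(c,c')_S=1$. At a prime $p\mid(c,c')$ we have $q\,\chi(c'/c)^2=G_p(c)\overline{G_p(c')}$. Also $\prod_{p|c}G_p(c)\chi_p(v)^2=\g'(v,c)$. So the first term of \eqref{right} gives the coefficient of $|\ell^*|^2$.

\emph{The other terms.} Let $d$ be the product of the primes at which another term is chosen, say a multiple of $|T^{j_p}|^2$. Write $c=dc_1$ and $z=\prod_{p|d}p^{j_p}$. On the left, \eqref{unit} shows that separating $d$ from $c_1$ produces the factor $\rs{c_1}d\rs d{c_1}=(d,c_1)_S\rs d{c_1}^2$. On the right it produces the inverse of this factor, since $G_p(c\epsilon)=\chi(\epsilon)^{-2}G_p(c)$. The symbol $(d,c_1)_S$ is constant on a class, and so it cancels against its conjugate.

The operators at the primes dividing $d$ are, up to a scalar of absolute value one independent of $c_1$, the components of $\pi(h^S(z))$. At the primes dividing $c_1$, this element acts by $\rs z{c_1}^{-2}$ on the left and by $\rs z{c_1}^2$ on the right. Move $h^S(z)$ to the places of $S$ by the substitution
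\begin{equation}\label{subst}
(m,v,g)\mapsto\big(mz^2,\ v/z,\ h_S(z)^{-1}g\big).
\end{equation}
This preserves $|v|\,\|g\|$, and by \eqref{scale} it contributes the factor $|z|^{-2}$. In the new variables we obtain $|d|^{-2}|\ell(\beta_d^d;m,v,g)|^2$ on the left and $|d|^{-2}|\ell^*(\beta_d;m,v/d,g)|^2$ on the right.

Thus a term $|T^j|^2$ at $(k,l)$ becomes the scalar $q^{-2j}$ at $(k+2j,l-j)$. The remaining terms of \eqref{left} add up, for $k,l\ge0$, to
$$q^2[k\ge2]+q^2[k=1,l\ge1]+q^2[k=0,l\ge2]+q^3[l\ge3]=q^2\lambda_p(m,v).$$
Those of \eqref{right} add up to
$$[k=0,l\ge1]+q[l\ge2]+[k\ge1,l\ge1]=[l\ge1]+q[l\ge2].$$
Replacing $v$ by $dv$ on the right gives $\lambda_d^*$. This proves \eqref{dual}.
\end{proof}

\section{The Constant Terms}\label{constant}

In this section we bound $P_0$ and $P_0^*$. For a sequence $\gamma$ put $A'(\gamma;v)=\sum_c\gamma(c)\g'(v,c)$. Note that $A'(\gamma^e;v)=A'(\gamma;ev)$.

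We shall use the large sieve for power residue symbols of a fixed order greater than one. Over squarefree ideals of norm at most $Z$ and $Y$, the square of the operator norm of the matrix of symbols is $\lesssim Z+Y+(ZY)^{2/3}$. This is Theorem~1.3 of Blomer, Goldmakher and Louvel \cite{B-G-L}; the quadratic case is in Goldmakher and Louvel \cite{G-L}.

\begin{lemma}\label{mean}
Let $\gamma$ have length $Y$, and let $Z\ge1$. Then $\sum_{|v|\le Z}|A'(\gamma;v)|^2\lesssim Z+YZ^{1/2}$. If $\gamma$ is standard, the same sum is $\lesssim Z(1+Y^2/Z)^{2/r}$.
\end{lemma}

\begin{proof}
For the first bound, sum over the squarefull part of $v$ and apply the large sieve. This gives $Z+YZ^{1/2}+(ZY)^{2/3}$, and the last term is at most the sum of the first two.

For the second bound, let
$$\Sigma(v,\q)=\sum_{c\in\eta,\ \q|c}|c|^{-1}V(|c|/Y)\,\g'(v,c),$$
where $c$ need not be squarefree. We claim that
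\begin{equation}\label{level}
\sum_{|v|\le Z}|\Sigma(v,\q)|^2\lesssim(1+Z/|\q|)\,(1+Y^2/Z)^{2/r}.
\end{equation}
By M\"obius inversion, $A'(\gamma;v)$ is a signed sum of the $\Sigma(v,\mathrm{lcm}(d,e^2))$ with $d\mid Q$ and $e$ squarefree. Only $e\mid v$ contribute. So Cauchy's inequality and \eqref{level}, summed over $|e|\le Z$, give the Lemma.

To prove \eqref{level}, choose $y,z\in(F_S^\times)^r$ with $|y|=Y$ and $|z|^2=Z$, and put $a=y/z$. By a partition of unity, $Y\Sigma(v,\q)=\sum_{0\ne c\in\q R}F_1(c/y)\g'(v,c)$, where $F_1$ is smooth and supported in a fixed compact subset of $F_S^\times$. Choose the representatives $v$ with $v/z^2$ in a fixed compact subset of $F_S$. Choose $F_2\in C_c^\infty(F_S)$ whose Fourier transform has absolute value at least $1$ there. Define $f$, supported in the big cell, by
$$f\big(h(a)^{-1}w(-1/c)n(x)\big)=F_1(c)F_2(x).$$
Form $E$ as in \eqref{fourier}, with $j=2$. Its $v$-th coefficient at $h(1/z)$ has absolute value at least $Z^{-1}Y|\Sigma(v,\q)|$.

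By the inequalities of Bessel and Sobolev, $Z^{-2}Y^2\sum_v|\Sigma(v,\q)|^2$ is bounded by the mean of $|E|^2$ over the region
$$N(F)\backslash N(\A)\,h(1/z)\,\mathcal C\,K_0(\q),$$
summed over finitely many derivatives of $f$. Here $\mathcal C\subset G_S$ is a fixed compact set. If $\mathrm{vol}$ denotes the volume of $K_0(\q)$, the region has measure $\asymp Z\cdot\mathrm{vol}$.

The region covers each point of $G(F)\backslash G(\A)$ at most $O(1+Z/|\q|)$ times. Indeed, the preimages of a point correspond to points of $F^2$ in an adelic box of volume $\asymp Z/|\q|$. If these points span $F^2$, their number is $O(Z/|\q|)$ by the geometry of numbers. Otherwise their ratios are units in a fixed compact set, and their number is bounded.

Finally, unfold one factor in $\|E\|^2$ and use \eqref{fourier} with $u=0$. The support of $f$ has measure $\ll|a|^2$. On it, the integral in \eqref{fourier} is $\lesssim1/|c|$, and it vanishes unless $|c|_\nu\ll|a|_\nu^2$ for all $\nu\in S$. Also $\g'(0,c)=0$ unless the ideal $c^2R$ is an $r$-th power. Therefore
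$$\|E\|^2\lesssim\mathrm{vol}\cdot|a|^2(1+|a|^2)^{2/r}.$$
Since $|a|^2=Y^2/Z$, these estimates combine to give \eqref{level}.
\end{proof}

For $0<\sigma<1$ let $\Lambda_\sigma(\gamma)$ be the value at $s=\sigma$ of $\sum_v|A'(\gamma;v)|^2|v|^{-s}$. This series is a finite linear combination of Hecke $L$-functions with moduli of norm $O(Y^2)$. Its residue at $s=1$ comes from the pairs with $cR=c'R$, and is $\lesssim1$. Let $\varrho\ge0$ be a smooth compactly supported function equal to $1$ near $0$. Shifting a contour to the left gives
\begin{equation}\label{cut}
\Lambda_\sigma(\gamma)=\sum_v|A'(\gamma;v)|^2|v|^{-\sigma}\varrho\Big(\frac{|v|}{X^\eps Y^2}\Big)+O(X^\eps Y^{2-2\sigma}).
\end{equation}
Define
$$\mathcal C_\sigma(\gamma)=\sum_d|d|^{-2}\sum_{e|d}|e|^{1-\sigma}\,(Y/|d|)^{2\sigma-2}\,\Lambda_\sigma(\gamma_d^e).$$

\begin{lemma}\label{cbound}
For every sequence $\gamma$ we have $|\mathcal C_{2/r}(\gamma)|\lesssim1$ and $-\mathcal C_{1-2/r}(\gamma)\lesssim1$. If $\gamma$ is standard, then also $\mathcal C_{1-2/r}(\gamma)\lesssim1$.
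\end{lemma}

\begin{proof}
By \eqref{cut}, $-\Lambda_\sigma(\gamma)\lesssim Y^{2-2\sigma}$. Since $r\ge4$, the first bound in Lemma~\ref{mean} gives $\Lambda_{2/r}(\gamma)\lesssim Y^{2-4/r}$. This proves the first two assertions.

Now let $\gamma$ be standard and $\sigma=1-2/r$. Consider the terms with $|v|\asymp Z$ in \eqref{cut} for $\gamma^e$. If $Z\le Y^2/|e|$, apply the second bound in Lemma~\ref{mean} to the variable $ev$. The terms contribute
$$\lesssim Z^{-\sigma}\cdot|e|Z\,(Y^2/|e|Z)^{2/r}=|e|^\sigma Y^{2-2\sigma}.$$
If $Z>Y^2/|e|$, the first bound gives $Z^{-\sigma}Y^2$, which is smaller. Hence $|e|^{1-\sigma}\Lambda_\sigma(\gamma^e)\lesssim|e|\,Y^{2-2\sigma}$. Apply this to each $\gamma_d$ and sum.
\end{proof}

\begin{lemma}\label{cformula}
Let $\beta$ have length $Y$. There are constants $C,C^*\ge0$ such that
\begin{align*}
\frac1M(P_0)_{c,c'}\big(\phi(\cdot/M)\big)&=C\Big(\frac{Y^2}M\Big)^{1-1/r}\Big(\frac{|cc'|}{Y^2}\Big)^{1-3/r}(\mathcal C_{1-2/r})_{c,c'},\\
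(P_0^*)_{c,c'}\big(\phi^*(M\cdot/|cc'|^2)\big)&=C^*\Big(\frac{Y^2}M\Big)^{1/r}\Big(\frac{|cc'|}{Y^2}\Big)^{3/r-1}(\mathcal C_{2/r})_{c,c'}.
\end{align*}
\end{lemma}

\begin{proof}
Write $c=d_0c_1$ and $c'=d_0c_1'$ with $d_0=(c,c')$. Let $\omega(v)=\rs v{c_1}^{-2}\rs v{c_1'}^2$. Since $c_1$ and $c_1'$ lie in the same class, $\omega$ is trivial on $R^\times$. So it is a primitive Hecke character of conductor $c_1c_1'$ whose components at $S$ are trivial. Put $L(s,\omega)=\sum_v\omega(v)|v|^{-s}$ and $\Gamma_{c,c'}=\g'(1,c)\overline{\g'(1,c')}$. By \eqref{twisted},
\begin{equation}\label{gamma}
\Gamma_{c,c'}=|d|\,\omega(d)^2\,\Gamma_{c/d,\,c'/d}\qquad(d\mid d_0).
\end{equation}
Put $y_p=\overline\omega(p)q^{-\sigma}$. The definition of $\mathcal C_\sigma$ and \eqref{gamma} give
\begin{equation}\label{ccoef}
(\mathcal C_\sigma)_{c,c'}=Y^{2\sigma-2}\,\Gamma_{c,c'}\,L(\sigma,\overline\omega)\prod_{p|d_0}\big(1-y_p+qy_p^2+q^2y_p^3\big).
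\end{equation}

We have $W_0(\theta_c)(g)=W_0(h_S(c)g)$ and $W_0(gh^S(c))=W_0(h_S(c)^{-1}g)$. By (a) and \eqref{scale}, for $c$ and $c'$ in the same class,
$$\int W_0(h_S(c)^{\pm1}g)\,\overline{W_0(h_S(c')^{\pm1}g)}\,\phi(\|g\|^2/Z)\,dg$$
is a nonnegative constant times $|cc'|^{\pm(1-1/r)}Z^{1/r}$. The same holds for $\phi^*$. Substituting this in the definition of $P_0^*$ gives the second formula at once, with $e\mid d$ arising from the expansion of $\lambda_d^*$.

For $P_0$ we have $\lambda_p(0,v)=1+q[p^3|v]$. With $x_p=\omega(p)q^{-2/r}$, the left side of the first formula is a constant times
$$M^{1/r-1}|cc'|^{1-1/r}L(2/r,\omega)\prod_{p|d_0}\big(1-x_p+x_p^{-1}+qx_p^2\big).$$
Hecke's functional equation, together with \eqref{twisted} and reciprocity, gives
$$L(2/r,\omega)=C'\,|c_1c_1'|^{-2/r}\,\Gamma_{c_1,c_1'}\,L(1-2/r,\overline\omega).$$
Here $C'$ is the factor that occurs for the trivial character, and it is positive. By \eqref{gamma},
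$$|c_1c_1'|^{-2/r}\Gamma_{c_1,c_1'}=|cc'|^{-2/r}\Gamma_{c,c'}\prod_{p|d_0}(qx_p^2)^{-1}.$$
For $\sigma=1-2/r$ we have $y_p=1/qx_p$, and so
$$(qx_p^2)^{-1}\big(1-x_p+x_p^{-1}+qx_p^2\big)=1-y_p+qy_p^2+q^2y_p^3.$$
Comparison with \eqref{ccoef} completes the proof.
\end{proof}

Put $\mathcal P_M(\beta)=M^{-1}P(\beta,1_{(0,M]})$ and $\mathcal P_H^*(\beta)=P^*(\beta,1_{(0,H]})$.

\begin{proposition}\label{ineq}
Let $\beta$ have length $Y$, and let $MH=Y^4$. Then
\begin{equation}\label{ineq1}
\mathcal P_M(\beta)\lesssim1+Y^2/M+\mathbb E\,\mathcal P^*_{X^\eps H}(\beta').
\end{equation}
If $\beta$ is standard, then also
\begin{equation}\label{ineq2}
\mathcal P^*_H(\beta)\lesssim1+Y^2/M+\mathbb E\,\mathcal P_{X^\eps M}(\beta').
\end{equation}
Here $\mathbb E$ denotes an average over shifts $\beta'$ of $\beta$, with respect to a measure that is independent of $\beta$.
\end{proposition}

\begin{proof}
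Bound $1_{(0,M]}$ by a multiple of $\phi(\cdot/M)$. Multiply \eqref{dual} by $\beta(c)\overline{\beta(c')}$ and sum. The terms $E_{c,c'}$ contribute $\lesssim1+Y^2/M$. By Lemmas~\ref{cbound} and \ref{cformula}, the same upper bound holds for the contributions of $P_0^*$ and of $-P_0$.

In $P^*$ the test function is $\phi^*\big(xH^{-1}(|cc'|/Y^2)^{-2}\big)$, where $x=|dv|^2\|g\|^2$. With a negligible error we restrict $x$ to $X^{-O(1)}\le x\le X^\eps H$. Write $\phi^*$ as a Mellin integral on the line $\Re s=\eps$. This separates $c$ from $c'$ and replaces $\beta$ by its shifts. Cauchy's inequality now gives \eqref{ineq1}.

For \eqref{ineq2}, use \eqref{dual} with $M$ replaced by $M(|cc'|/Y^2)^2$. Then the test function on the right is $\phi^*(\cdot/H)$, which is independent of $c$ and $c'$. In Lemma~\ref{cformula} the change only replaces $\beta$ by a shift. Argue as before with the two sides exchanged. This time we need an upper bound for $P_0$, and Lemma~\ref{cbound} provides it for standard sequences.
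\end{proof}

\section{The Periodicity Estimate}\label{inflation}

The form $P^*$ has two useful properties, which we combine in one statement.

\begin{lemma}\label{absorb}
For $B,\Delta\ge1$ we have $\sum_{|f|\le B}\mathcal P_H^*(\beta^f)\lesssim\Delta^{-3/2r}\,\mathcal P^*_{HB^2\Delta}(\beta)$, where $f$ runs over $(R\smallsetminus0)/U$.
\end{lemma}

\begin{proof}
We have $\ell^*((\beta^f)_d;m,v,g)=\rs fd^2\ell^*(\beta_d;m,vf,g)$ and $\lambda_d^*(v)\le\lambda_d^*(vf)$. Each product $vf$ arises $\lesssim1$ times. So the left side is $\lesssim\mathcal P^*_{HB^2}(\beta)$.

Since $W_m(gh^S(c))=W_{mc^2}(h_S(c)^{-1}g)$, periodicity gives
$$\ell^*(\beta_d;me^{2r},v,g)=|e|^{1-r}\,\ell^*(\beta_d;m,v,h_S(e^r)g).$$
By \eqref{scale}, the term of index $me^{2r}$ in $\mathcal P^*_{H|e|^{2r}}$ is $|e|^2$ times the term of index $m$ in $\mathcal P^*_H$. Sum over $|e|\le\Delta^{1/2r}$. Each index arises $\lesssim1$ times, and $\sum|e|^2\gg\Delta^{3/2r}$. Hence $\mathcal P^*_H(\beta)\lesssim\Delta^{-3/2r}\mathcal P^*_{H\Delta}(\beta)$ for every $H$.
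\end{proof}

We now pass from $P$ to a mean value of Gauss sums. Put $A(\beta;u)=\sum_c\beta(c)\g(u,c)$ and
$$\mathcal T_M(\beta)=\sum_{v,m}\Omega_M(m,v)\sum_{b^2|m}|A(\beta_b^b;mv^2)|^2.$$

\begin{lemma}\label{equiv}
For every sequence $\beta$,
$$\mathcal T_M(\beta)\lesssim\sum_d|d|^{-1}\mathcal P_{M/|d|^2}(\beta_d),\qquad\mathcal P_M(\beta)\lesssim\sum_d|d|^{-1}\mathcal T_{M/|d|^2}(\beta_d).$$
\end{lemma}

\begin{proof}
In $\ell$ expand each factor $\Theta=q^{1/2}T^0+T^{-1}$, and let $e$ be the product of the primes at which $T^{-1}$ is chosen. The computation leading to \eqref{subst}, with $d=e$ and $z=1/e$, gives
\begin{equation}\label{exp1}
\ell(\beta;m,v,g)=\sum_{e^2|m}\xi_e\,|e|^{-1}\,W_{m/e^2}(h_S(e)g)\,A(\beta_e;mv^2/e^2),
\end{equation}
where $|\xi_e|\le1$. Expanding $q^{1/2}T^0=\Theta-T^{-1}$ instead gives
\begin{equation}\label{exp2}
W_m(g)\,A(\beta;mv^2)=\sum_{e^2|m}\xi_e'\,|e|^{-1}\,\ell(\beta_e;m/e^2,v,h_S(e)g),
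\end{equation}
where $|\xi_e'|\le1$. In both formulas we use $|\sum_e|e|^{-1}x_e|^2\lesssim\sum_e|e|^{-1}|x_e|^2$. By \eqref{scale}, removing $h_S(e)$ changes $M$ into $M/|e|^2$, both in the range of integration and in the factor $1/M$.

For the first inequality apply \eqref{exp2} to $\beta_b^b$. Only $e$ prime to $b$ occur, so $b^2$ divides $m/e^2$ and $\lambda_b(m/e^2,v)\ge1$.

For the second inequality, note that
$$\lambda_d(m,v)\lesssim\sum_{d=bd'}[b^2|m]\,[d'|v]\,|d'|,$$
and that $\ell(\beta_d^d;m,d'v,g)=\ell((\beta_{d'})_b^b;m,v,g)$. Replace $v$ by $d'v$. This changes $M$ into $M/|d'|^2$ and leaves the factor $|d'|^{-1}$. Then apply \eqref{exp1}.
\end{proof}

For $\kappa\ge0$ let $a(\kappa)$ be the infimum of the numbers $a\ge0$ with the following property. For every $C$ there is a $k$ such that
$$\mathcal T_M(\beta)\ll X^a\,\|V\|_{C^k}^2\qquad\text{whenever }M\le X,\quad Y^2\le X,\quad Y^2\le X^\kappa M,$$
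for all $\beta$ of the standard shape, with any smooth $V$ supported in $[1/2,2]$ and any $|Q|\le X^C$.

Since $k$ is fixed before $\eps$ is chosen, we have $\mathcal T_M(\beta)\lesssim X^{a(\kappa)}$ for standard sequences in this range. Conversely, each of our estimates involves only finitely many derivatives of $V$, and so a bound for all standard sequences gives a bound for $a(\kappa)$. By \eqref{decay}, $a(\kappa)$ is finite. Since $M\mathcal T_M$ increases with $M$, we have $a(\kappa+\delta)\le a(\kappa)+\delta$. Consequently, if the three conditions hold only up to factors $X^\delta$, then $\mathcal T_M(\beta)\lesssim X^{a(\kappa)+O(\delta)}$.

\begin{proposition}\label{key}
Let $\beta$ be standard of length $Y$, and let $B,\Delta\ge1$. Suppose that $M\le X$, $Y^2\le X$ and $Y^2B^2\Delta\le X^\kappa M$. Let $0\le\alpha_f\le\alpha$ be numbers with $\sum_f\alpha_f\lesssim1$. Then
$$\sum_{|f|\le B}\alpha_f\,\mathcal T_M(\beta^f)\lesssim X^\kappa+\alpha\,\Delta^{-3/2r}X^{a(\kappa)}.$$
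\end{proposition}

\begin{proof}
We may assume that $\alpha\lesssim1$. The hypotheses remain true when $(M,Y)$ is replaced by $(M/|d|^2,Y/|d|)$. By the first part of Lemma~\ref{equiv}, it is therefore enough to prove the bound with $\mathcal P$ in place of $\mathcal T$. Put $H=Y^4/M$ and $M'=M/B^2\Delta$. By \eqref{ineq1} and Lemma~\ref{absorb},
$$\sum_f\alpha_f\,\mathcal P_M(\beta^f)\lesssim X^\kappa+\alpha\,\Delta^{-3/2r}\,\mathbb E\,\mathcal P^*_{X^\eps HB^2\Delta}(\beta').$$
The sequences $\beta'$ are standard. So \eqref{ineq2} bounds the last average by $X^\kappa+\mathbb E\,\mathcal P_{X^\eps M'}(\beta'')$, with $\beta''$ standard. Since $Y^2\le X^\kappa M'$, the second part of Lemma~\ref{equiv} gives $\mathcal P_{X^\eps M'}(\beta'')\lesssim X^{a(\kappa)}$.
\end{proof}

Taking the single term $f=1$ and $\Delta=X^\kappa$, we obtain
\begin{equation}\label{first}
a(0)\le\max\Big(\kappa,\ a(\kappa)-\frac{3\kappa}{2r}\Big).
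\end{equation}

\section{The Functional Equation and the Proofs of the Theorems}\label{final}

We now bound $a(\kappa)$ in terms of $a(0)$. Put
$$\mathcal S(u;Y)=\sum_{c\in\eta}|c|^{-1}V(|c|/Y)\,\g(u,c),$$
where $c$ need not be squarefree. Let $\mathcal S^*(u;Z)$ be the supremum of $|\mathcal S(u;Y)|$ over all $Y\le Z$, all classes and all weights. As usual, the value of $\eps$ in the definition of a weight may increase from one side of an inequality to the other.

\begin{lemma}\label{short}
If $|u|\le Z^2$, then
$$|\rho(u,\eta)|\lesssim Z^{-1/r}\mathcal S^*(u;X^\eps Z),\qquad\mathcal S^*(u;Y)\lesssim(1+Y/Z)^{1/r}\,\mathcal S^*(u;X^\eps Z).$$
\end{lemma}

\begin{proof}
Let $z=1/r$ or $\Re z=\eps$. By Cauchy's theorem,
$$2\pi i\,Z^z\,\Xi(z,u,\eta)=\int_{(2)}\Xi(s,u,\eta)\,Z^s\frac{e^{(s-z)^2}}{s-z}\,ds+\int_{(2)}\Xi(-s,u,\eta)\,Z^{-s}\frac{e^{(s+z)^2}}{s+z}\,ds.$$
Apply (c) in the second integral, and note that $|u|/Z\le Z$. In both integrals split $\mathcal D$ by a smooth dyadic partition of unity. The pieces with $|c|>X^\eps Z$ are negligible, as one sees by moving the contour to the right. For the other pieces move it to $\Re s=2\eps$. No pole is crossed; when $z=1/r$ this is due to the factor $s^2-r^{-2}$. By Stirling's formula we obtain the bound for $\rho$, and also
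$$|\mathcal D(z,u,\eta)|\lesssim\mathcal S^*(u;X^\eps Z)\qquad(\Re z=\eps,\ |z|\le X^\eps).$$
Finally, write $\mathcal S(u;Y)$ as a Mellin integral of $\mathcal D$, and move the contour past the pole to $\Re s=\eps$. This gives the second bound.
\end{proof}

Fix $Q$. Given $m$ and $v$, put $u=mv^2$ and $\mathfrak n=mvQ$. For $x\in F^\times$ composed of primes dividing $\mathfrak n$, put
$$\mathcal A(x;Y)=\sum_{c\in\eta,\ (c,\mathfrak n)=1}|c|^{-1}V(|c|/Y)\rs xc^{-1}\g(1,c),$$
and define $\mathcal A^*(x;Z)$ in the same way as $\mathcal S^*$. Suppose that $\beta$ is standard, with length $Y$ and modulus $Q$, and that the primes of $f$ divide $\mathfrak n$. Then the term indexed by $m,v,b$ in $\mathcal T_M(\beta^f)$, for squarefree $b$ prime to $fQ$, is
\begin{equation}\label{term}
\Omega_M(m,v)\,\big|\mathcal A\big(u/(bf)^2;\,Y/|b|\big)\big|^2.
\end{equation}

From now on $b$ runs over the squarefree elements prime to $Q$ with $b^2\mid m$. The variable $f$ runs over generators of the divisors of the $r$-th power of the radical of $\mathfrak n$. Put $\alpha(f)=\prod_{p|f}q^{-1}$, so that $\alpha(f)\le|f|^{-1/r}$.

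Let $x\in R$, and in $\mathcal S(x;Y)$ factor out the part of $c$ that is composed of primes dividing $\mathfrak n$. Write this part as $f$ times an $r$-th power, with $f$ free of $r$-th powers. By \eqref{twisted} and the values of the Gauss sums at prime powers,
\begin{equation}\label{expand}
\mathcal S^*(x;Z)^2\lesssim\sum_f\alpha(f)\,\mathcal A^*\big(x/f^2;\,Z/|f|\big)^2.
\end{equation}

\begin{lemma}\label{maximal}
Let $M\le X$, $Z^2\le X$ and $Z^2\le X^\kappa M$. Let $\delta\ge0$ and $B_0\ge1$. Then
\begin{multline*}
\sum_{v,m}\Omega_M(m,v)\sum_b\ \sum_{|t|\le X^\delta}\ \sum_{|f|\ge B_0}\alpha(f)\,\mathcal A^*\Big(\frac u{(btf)^2};\,\frac{X^\delta Z}{|bf|}\Big)^2\\
\lesssim X^{O(\delta)}\big(X^\kappa+B_0^{-1/r}X^{a(\kappa)}\big),
\end{multline*}
where $t$ runs over generators of ideals composed of primes dividing $\mathfrak n$.
\end{lemma}

\begin{proof}
Move the primes common to $b$ and $f$ from $b$ into $f$. Then move those common to $b$ and $t$ from $b$ into $t$. This does not change $btf$ or $\alpha(f)$, and it does not increase $|bf|$. Each new triple arises $\lesssim1$ times. So we may assume that $b$ is prime to $tf$. In exchange we must allow $|t|\le X^{2\delta}$, and exponents up to $r+1$ in $f$. We still have $\alpha(f)\le B_0^{-1/r}$. Moreover the sum of $\alpha(f)$ over all $f$ of norm $X^{O(1)}$ with such exponents is $\lesssim1$.

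Let $V_0$ define a smooth dyadic partition of unity. By Mellin inversion, $\mathcal A^*(x;Z')^2$ is
$$\lesssim\sum_\eta\ \sum_{2^j\le4Z'|b|}\ \int_{|y|\le X^\eps}\big|\mathcal A(x;2^j/|b|)\big|^2\,dy,$$
where $\mathcal A$ is formed with the class $\eta$ and the weight $V_0(\xi)\xi^{iy}$. Fix $t$, $j$, $y$ and a dyadic range $|f|\asymp B$. By \eqref{term}, what remains is bounded by sums of the form $\sum_f\alpha(f)\mathcal T_M(\beta^{tf})$. Here $\beta$ is standard, independent of $f$, and of length $2^j\ll X^\delta Z/B$. Apply Proposition~\ref{key} with $\Delta=1$.
\end{proof}

\begin{proposition}\label{second}
For $\kappa>0$ we have $a(\kappa)\le\max\big(\kappa,\ a(0)+\kappa/r\big)$.
\end{proposition}

\begin{proof}
Let $\beta$, $Y$ and $M$ be as in the definition of $a(\kappa)$, and fix a small $\delta>0$. Consider a term \eqref{term} of $\mathcal T_M(\beta)$. Put $x=u/b^2$ and $Y_b=Y/|b|$. We may assume that $|x|\le X^\eps M/|b|^2$. For $x'\in F^\times$ let $x'_0\in R$ be an element free of $r$-th powers such that $x'/x'_0$ is an $r$-th power.

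The sum $\mathcal A(x;Y_b)$ is the part of $\mathcal S(x_0;Y_b)$ in which $c$ is prime to $\mathfrak n$. For each nonzero term of $\mathcal S(x_0;Y_b)$, let $f$ be the part of $c$ composed of primes dividing $\mathfrak n$. Each prime of $f$ has exponent $\ord_px_0+1\le r$, and $|\g(x_0,f)|\le|f|\,\alpha(f)^{1/2}$. With $\mu$ the M\"obius function,
$$[f=1]=\sum_{e|f,\ |e|\le X^\delta}\mu(e)+O\big(X^\eps\,[\,|f|>X^\delta]\big).$$
Let $\mathcal S_e$ denote the sum $\mathcal S$ restricted to $c$ prime to $e$. By inclusion and exclusion, the condition $e\mid c$ can be expressed through the sums $\mathcal S_{e'}$ with $e'\mid e$. Hence
\begin{equation}\label{sieve}
|\mathcal A(x;Y_b)|^2\lesssim\max_e|\mathcal S_e(x_0;Y_b)|^2+\sum_{|f|>X^\delta}\alpha(f)\,\mathcal A^*\big(x/f^2;\,Y_b/|f|\big)^2,
\end{equation}
where $e$ runs over the squarefree divisors of $\mathfrak n$ of norm at most $X^\delta$. By Lemma~\ref{maximal}, with $0$ in place of its parameter $\delta$ and with $B_0=X^\delta$, the last sum contributes
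$$\lesssim X^\kappa+X^{a(\kappa)-\delta/r}$$
to $\mathcal T_M(\beta)$.

Next we remove the condition $(c,e)=1$. Let $p\mid e'\mid e$, and put $i=\ord_px'_0+1$. By \eqref{twisted},
$$\mathcal S_{e'}(x'_0;Y')=\mathcal S_{e'/p}(x'_0;Y')-\xi\,\mathcal S_{e'}\big((x'/p^{2i})_0;\,Y'/q^i\big),\qquad|\xi|\le q^{-1/2},$$
where the last sum is formed with another class. Take the supremum over all classes, all $Y'\le Y_b$, and all $x'=x/t^2$ with $t\mid e^{r-1}$. The last term can then be moved to the left side. Doing this for one prime at a time, we get
$$|\mathcal S_e(x_0;Y_b)|\lesssim\max_{t|e^{r-1}}\mathcal S^*\big((x/t^2)_0;\,Y_b\big).$$

The element $(x/t^2)_0$ has norm at most $Z^2$, where $Z=X^{r\delta}M^{1/2}/|b|$. Also $(Y_b/Z)^2\le X^\kappa$. So Lemma~\ref{short} and \eqref{expand} give
$$|\mathcal S_e(x_0;Y_b)|^2\lesssim X^{\kappa/r}\sum_{|t|\le X^{r\delta}}\sum_f\alpha(f)\,\mathcal A^*\Big(\frac u{(btf)^2};\,\frac{X^{(r+1)\delta}M^{1/2}}{|bf|}\Big)^2.$$
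By Lemma~\ref{maximal} with $\kappa=0$, this contributes $\lesssim X^{\kappa/r+a(0)+O(\delta)}$. We have shown that
$$a(\kappa)\le\max\big(\kappa,\ a(\kappa)-\delta/r,\ a(0)+\kappa/r+O(\delta)\big).$$
Since $a(\kappa)$ is finite, the middle entry can be dropped. Now let $\delta$ tend to $0$.
\end{proof}

Combining \eqref{first} with Proposition~\ref{second}, we find that
$$a(0)\le\max\big(\kappa,\ a(0)-\kappa/2r\big)$$
for every $\kappa>0$. Therefore $a(0)=0$.

\begin{proof}[Proof of Theorem~\ref{th1}]
Let $|m|\le X$, and take $Q=v=1$. By Lemma~\ref{short} and \eqref{expand},
$$\tau(m)^2\lesssim\sum_f\alpha(f)\,\mathcal A^*\big(m/f^2;\,X^{1/2+\eps}/|f|\big)^2.$$
Apply Lemma~\ref{maximal} with $\kappa=0$, and keep only the terms with $v=b=t=1$. Since $a(0)=0$, for each fixed $C$ we get
\begin{equation}\label{mixed}
\sum_{|m|\le X}\Omega_{CX}(m,1)\,\tau(m)^2\lesssim1.
\end{equation}
This holds for every theta function. The upper bound now follows from Lemma~\ref{compare}(ii) by summing over dyadic ranges.

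For the lower bounds, take $\theta\ne0$ and apply \eqref{dual} with $c=c'=1$ and $M=X^{1-\eps}$. The term $P^*$ is negligible by \eqref{decay}, and the constant terms are $O(M^{-1/r})$ by Lemma~\ref{cformula}. So the term $P$ on the left side is $C_1\|\theta\|^2+o(1)$. Put $X_v=X/|v|^2$. By \eqref{decay} and Lemma~\ref{compare}(i),
$$1\lesssim\sum_v|v|^{-2}\,X_v^{1/r-1}\sum_{|m|\le X_v}|m|^{-1/r}\tau(m)^2.$$
Let $\Sigma(X)$ be the sum in the Theorem, and let $\mathcal N$ be the number of its nonzero terms. By Cauchy's inequality the inner sum is
$$\ll\Sigma(X_v)^{1/2}\min(X_v,\mathcal N)^{1/2-1/r}.$$
Using $\Sigma(X_v)\le\Sigma(X)$ and the first entry of the minimum, we get $1\lesssim(\Sigma(X)/X)^{1/2}$. Using $\Sigma(X_v)\lesssim X_v$ and the second entry, we get $1\lesssim(\mathcal N/X)^{1/2-1/r}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Restrict the cuspidal vector $\theta$ to $\widetilde G(\A)$, and use it to define $W_m$ and $\Omega_M$. In the proof of \eqref{mixed}, the form $\theta$ entered only through its square integrability, the estimate \eqref{decay}, its constant term, and the identity for $W_{me^{2r}}$ in (b). The constant term is now zero. By the local periodicity theorem of \cite{K-P}, Section~I.4, the identity in (b) holds up to a factor of absolute value one that depends only on $e$. This factor does not affect Lemma~\ref{absorb}. So \eqref{mixed} holds for $\theta$ and for its derivatives. As in Lemma~\ref{compare}(ii), Sobolev's inequality bounds $\tau_\theta(m)^2$ by $X\sum\Omega_{CX}(m,1)$ for $X/2<|m|\le X$, and the Theorem follows.
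\end{proof}

\end{document}
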